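\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fS}{\mathfrak S}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
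\newcommand{\lk}{\mathrm{link}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\bs}{\backslash}
\newcommand{\norm}[1]{\Vert#1\Vert}

\begin{document}
\title[Linking numbers in short intervals]{Linking numbers of modular knots in short intervals and at a single length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the closed geodesics on the modular surface that have a prescribed linking number with the trefoil and norm in any interval $[x,x+x^{1/2+\epsilon}]$, and we show that they equidistribute. The exponent $1/2$ is optimal, while the trace formula stops at $3/4$. This follows from a local limit theorem for the geodesics of a single length, which holds for all traces up to $T$ with $T^{o(1)}$ exceptions. The proof combines amplification by the class group with a stable form of Ihara's lemma.
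\end{abstract}

\maketitle

\section{Introduction}
Let $\cM=\PSL_2(\Z)\bs\HH$ be the modular surface, and let $\mu$ be the Liouville probability measure on $T^1\cM$. Since $T^1\cM$ is the complement of a trefoil in the three-sphere, every oriented closed geodesic $\gamma$ has a linking number $\lk(\gamma)$ with the trefoil. Ghys \cite{Gh} identified this number with the Rademacher function. Sarnak and Mozzochi \cite{Sa,Mz} showed that, among the primitive geodesics of length at most $\ell$, the proportion with linking number $n$ is asymptotic to the Cauchy density
\[P(n,\ell)=\frac{3\ell}{9\ell^2+\pi^2n^2}.\]
Kelmer \cite{Ke} proved that those with linking number $\pm n$ equidistribute in $T^1\cM$, and Burrin and von Essen \cite{BE} extended the counting results to other surfaces.

All of these theorems average over a long range of lengths. When the linking number is left free, much less averaging is needed. The possible lengths are
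\[\ell_t=2\log\varepsilon_t,\qquad \varepsilon_t=\tfrac12\big(t+\sqrt{t^2-4}\big),\]
where the \emph{trace} $t\geq3$ is an integer. By Duke's theorem \cite{Du}, the geodesics of a single length equidistribute. Bykovskii \cite{By} proved the prime geodesic theorem for norms $e^{\ell(\gamma)}$ in any interval $[x,x+x^{1/2+\epsilon}]$, and this exponent is optimal because consecutive norms are about $2\sqrt x$ apart.

With a prescribed linking number, the available tool is the trace formula of real weight. Its error term is $x^{3/4}$, so it only sees blocks of more than $T^{1/2}$ consecutive traces near $T$. The arithmetic methods that go further \cite{By,SY,AR} handle congruence conditions, and these determine the linking number only modulo $12$. In this paper we remove the averaging for all but very few lengths.

Let $\cC^t$ be the set of oriented primitive closed geodesics of length $\ell_t$, and let $\cC^t_n$ be the subset with linking number $n$. At a single length there are local obstructions (for example, $\lk(\gamma)$ is even when $t$ is odd). We record them in the factor
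\[\fS_t(n)=24\,\frac{|\{\gamma\in\cC^t:\lk(\gamma)\equiv n\bmod24\}|}{|\cC^t|}.\]

\begin{thm}\label{t:local}
There is a set $\cE\subset\mathbb N$, with $|\cE\cap[1,T]|=O_\epsilon(T^\epsilon)$ for every $\epsilon>0$, such that for all $t\notin\cE$ and all $n\in\Z$
\[\left|\frac{|\cC^t_n|}{|\cC^t|}-\fS_t(n)P(n,\ell_t)\right|\leq\ell_t^{-1-1/21}.\]
\end{thm}

Call $n$ \emph{admissible} for $t$ if some geodesic of discriminant $t^2-4$ has linking number congruent to $n$ modulo $24$. For instance, every $n\equiv t-3\pmod{24}$ is admissible. We say that a sequence of finite sets $\cC'$ of closed geodesics \emph{equidistributes} if
\[\frac1{|\cC'|}\sum_{\gamma\in\cC'}\frac1{\ell(\gamma)}\int_\gamma F\longrightarrow\int_{T^1\cM}F\,d\mu\qquad\text{for all }F\in C_c(T^1\cM).\]
Theorem \ref{t:local} gives Duke's theorem with a prescribed linking number.

\begin{thm}\label{t:duke}
Let $t\to\infty$ outside $\cE$, and let $n=n(t)$ be admissible for $t$, with $|n|\leq\ell_t^{1.01}$. Then $|\cC^t_n|\sim\fS_t(n)P(n,\ell_t)|\cC^t|>0$, and the sets $\cC^t_n$ equidistribute.
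\end{thm}

The set $\cE$ is too small to affect any block of $T^\epsilon$ traces. We therefore obtain Bykovskii's theorem with a prescribed linking number, with no exceptional intervals.

\begin{thm}\label{t:short}
Fix $\epsilon>0$, and let $x\to\infty$ with $x^{1/2+\epsilon}\leq h\leq x$. Let $\cC_n(x,h)$ be the set of primitive closed geodesics with $\lk(\gamma)=n$ and $x<e^{\ell(\gamma)}\leq x+h$. Then, uniformly for $n=O(\log x)$,
\[|\cC_n(x,h)|\sim P(n,\log x)\frac h{\log x},\]
and the sets $\cC_n(x,h)$ equidistribute. In particular, $|\cC_n(x,h)|\sim\frac{h}{3\log^2x}$ for fixed $n$.
\end{thm}

The proof estimates the average of $e^{2\pi i\theta\,\lk(\gamma)}$ over $\cC^t$. Suppose that this average is too large for $T^\epsilon$ traces. The class group permutes the geodesics of each trace, so the same bias is shared by a very large family of Hecke translates of the linking number. These traces also supply enough geodesics that a typical one shares each of its halves with many others. We walk from geodesic to geodesic, keeping the two halves alternately. This produces a long random path on a congruence cover, along which all the translates are correlated with functions of the two ends of the path. A spectral gap for the Laplacian twisted by products of the translates rules this out. When $\theta$ is near a rational with small denominator, the gap comes from the congruence subgroup property of $\SL_2(\Z[1/p])$.

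\begin{rem}
The count of nearby pairs in \S\ref{s:pairs} is a version of Linnik's basic lemma (see \cite{ELMV}) with two discriminants and a level. Playing a high multiplicity against a count of paths goes back to Sarnak and Xue \cite{SX}. Gluing relations along their halves is the mechanism behind Gromov's density $1/2$ threshold for random groups \cite{Gr}. The Cauchy--Schwarz argument in \S\ref{s:indep} is that of Babai, Nisan and Szegedy \cite{BNS}, and the local correction in \S\ref{s:ihara} is adapted from the work of Kaufman, Kazhdan and Lubotzky \cite{KKL} and of Evra and Kaufman \cite{EK}.
\end{rem}

\begin{rem}
The theorems are unconditional, but we do not prove that $\cE$ is finite. The need for $T^\epsilon$ traces comes from the diagonal term in Proposition \ref{p:pairs}.
\end{rem}

\section{Background and notation}
We write $A\lesssim B$ for $A=O(B)$, and $e(y)=e^{2\pi iy}$. The symbol $\E$ denotes an expectation or a uniform average. Fix $\delta>0$ such that $1/\delta$ is an integer greater than $100$; implied constants may depend on $\delta$. Throughout, $T$ is large, $t\in[T,2T]$, and
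\[D=t^2-4,\qquad\LL=2\log T=\ell_t+O(1),\qquad Z=\LL^{100/\delta}.\]

\subsection{The modular surface and its covers}
Let $G=\PSL_2(\R)$, $\Gamma=\PSL_2(\Z)$ and $X=\Gamma\bs G=T^1\cM$. The geodesic flow is right multiplication by $a_s=\diag(e^{s/2},e^{-s/2})$. We identify $\Gamma g$ with the lattice $\Z^2g$ up to scaling, and put $\hgt(w)=\max_{\gamma\in\Gamma}\Im(\gamma w)$.

The space $X_N=\Gamma_0(N)\bs G$ parametrizes lattices together with a sublattice having cyclic quotient of order $N$. For $d\mid N$, the map $\pi_d:X_N\to X$ induced by $w\mapsto dw$ selects the intermediate lattice of index $d$. All quotients carry their invariant probability measures.

We use two spectral gaps. By Selberg's theorem \cite{Se}, the spectrum of the Laplacian on functions of mean zero on any congruence surface lies in $[3/16,\infty)$. The normalized Hecke operator attached to $\diag(M,1)$ has norm $O(M^{-1/5})$ on functions of mean zero, uniformly in any level prime to $M$ (see \cite{COU}).

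Write $\mathsf C$ for complex conjugation. If $|f|\leq1$ on $X$ and $M_1,\dots,M_m$ are pairwise coprime, then, with $M_I=\prod_{i\in I}M_i$,
\begin{equation}\label{e:box}
\int_{X_{M_1\cdots M_m}}\prod_{I\subseteq\{1,\dots,m\}}\mathsf C^{|I|}f\circ\pi_{M_I}=\Big|\int_Xf\Big|^{2^m}+O\big(2^m\max_iM_i^{-1/5}\big).
\end{equation}
Indeed, the left side is the inner product of the corresponding integrand for $M_1,\dots,M_{m-1}$ with its image under the Hecke operator for $M_m$, so \eqref{e:box} follows by induction.

\subsection{Linking numbers}
Let $\Delta=\eta^{24}$, and consider the $\Gamma$-invariant form
\[\sigma=\frac1{2\pi}\,d\arg\Delta-\frac3\pi\frac{dx}y.\]
We have $|\sigma|\lesssim\hgt$, and $d\sigma$ is a constant multiple of the area form. Along a geodesic $z(s)$, the form $2\pi\sigma$ is the variation of the argument of $\Delta(z)\dot z^6$. Ghys's theorem says that $\lk(\gamma)=\int_\gamma\sigma$. We write $J(w,w')$ for the integral of $\sigma$ over the geodesic segment $[w,w']$, and $J_a(x)$ for its integral over the segment of length $a$ with initial vector $x\in X$. Since $|J_1|\lesssim\hgt$,
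\begin{equation}\label{e:J1}
\int_X|e(\beta J_1)-1|^2\lesssim|\beta|.
\end{equation}

Let $\sigma_d$ be the pullback of $\sigma$ under $w\mapsto dw$. The form $\sigma_d-\sigma$ is closed, being $\frac1{2\pi}$ times the variation of the argument of $\Delta(dw)/\Delta(w)$. We recall two cases of the transformation law for eta quotients \cite[Theorem 1.64]{On}, for $d$ prime to $6$. First, $\eta(dw)/\eta(w)^d$ has weight $\frac{1-d}2$ and character $(\frac\cdot d)$ on $\Gamma_0(d)$. Second, if $d$ is a square then $\eta(dw)/\eta(w)$ is $\Gamma_0(d)$-invariant, so the periods of $\sigma_d-\sigma$ lie in $24\Z$.

The next lemma is the Cauchy law of Guivarc'h and Le Jan \cite{GL} with a rate. We prove it with the eigenfunction used in \cite{Sa}.

\begin{lem}\label{l:haar}
For $|\beta|\leq1$ and $a\geq0$ we have $\int_Xe(\beta J_a)=e^{-6|\beta|a}+O(|\beta|^{1/2})$.
\end{lem}
\begin{proof}
We may assume $\beta>0$. Put $u=(y^6|\Delta|)^\beta$. In the disc coordinate $\zeta$ centered at $w$, write $\Delta(z)dz^6=\tilde\Delta(\zeta)d\zeta^6$. If $w'$ has coordinate $\zeta$ and is at distance $a$ from $w$, then
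\[e(\beta J(w,w'))u(w')=u(w)\cosh(a/2)^{-12\beta}\big(\tilde\Delta(\zeta)/\tilde\Delta(0)\big)^\beta.\]
The last factor is holomorphic, so it has mean $1$ on circles. Now integrate over $w$ and use $\norm{u-1}_1\lesssim\beta^{1/2}$.
\end{proof}

\subsection{Geodesics of a given trace}
Let $\cP_t=\{x\in X:xa_{\ell_t}=x\}$, with its normalized length measure $\mu_t$, and put $\Psi=J_{\ell_t}$ on $\cP_t$. To $x=\Gamma g\in\cP_t$ we attach the matrix $A=ga_{\ell_t}g^{-1}\in\SL_2(\Z)$, of trace $t$. The orbits in $\cP_t$ correspond to the classes of binary quadratic forms of discriminant $D$. The forms of content $u$ contribute length $2\sqrt D\,u^{-1}L(1,\chi_{D/u^2})$, and the total length is
\[|\cP_t|=2\sqrt D\,L(1,D),\qquad L(s,D)=\frac{\zeta(2s)}{\zeta(s)}\sum_{q\geq1}\frac{\rho_q}{q^s},\]
where $\rho_q=|\{b\bmod2q:b^2\equiv D\bmod4q\}|$ (see \cite[\S2]{SY}). The orbits that are not in $\cC^t$ have total length at most $t^{1/2+o(1)}$.

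Let $\chi$ be the character of $\Q(\sqrt D)$. We call $t$ \emph{regular} if $L(s,\chi)\neq0$ for $\Re s\geq1-\delta/20$ and $|\Im s|\leq T$. Distinct $t\in[T,2T]$ give distinct fields, because a totally positive quadratic unit greater than $1$ exceeds $2.6$. The zero density estimate \cite[Theorem 12.2]{Mo} therefore shows that all but $O(T^\delta)$ of these $t$ are regular.

For regular $t$, the explicit formula and the classical zero-free region give $\sum_{p\leq y}\chi(p)\lesssim y/\log^3y$ for $y\geq Z$. Hence $(\frac Dp)=1$ for at least a third of the primes in $[Z,2Z]$, and
\begin{equation}\label{e:euler}
L(1,\chi)\sim\prod_{p\leq Z}\big(1-\chi(p)/p\big)^{-1},\qquad|\cP_t|\gtrsim T/\LL.
\end{equation}
Moreover, for regular $t$,
\begin{equation}\label{e:cusp}
\mu_t(\hgt>Y)\lesssim1/Y\qquad(1\leq Y\leq\LL^2).
\end{equation}
To see this, put $y=\sqrt D/Y$. The excursions above height $Y$ have total length $\lesssim\sum_{q\leq y}\rho_q(1+\log(y/q))$. The bound $L(\frac12+iv,D)\lesssim(1+|v|)^{O(1)}D^{1/6+\epsilon}$ of Conrey and Iwaniec (see \cite[\S5]{SY}) and a contour shift give $\sum_{q\leq y'}\rho_q\lesssim y'L(1,D)+\sqrt{y'}D^{1/5}$ for every $y'$, and \eqref{e:cusp} follows.

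\subsection{Twisted Laplacians}
Let $\Gamma'$ be a congruence subgroup and $\chi:\Gamma'\to\R/\Z$ a character. Let $\lambda(\chi;\Gamma')$ be the bottom of the spectrum of the Laplacian on functions with $\phi(\gamma w)=e(\chi(\gamma))\phi(w)$. It is the infimum of the energy $\norm{\nabla\phi}^2$ over such $\phi$ of norm $1$, and it is $O(1)$. Let $\lambda^*(\chi)$ be the infimum of $\lambda(\chi;\Gamma'')$ over all congruence subgroups $\Gamma''\subseteq\Gamma'$. It is unchanged under conjugation by $\GL_2^+(\Q)$. A closed invariant form defines a character through its periods modulo $1$, and we use the same notation for such forms.

The average $S_a$ over circles of radius $a$ acts on the spectral value $\lambda$ by the spherical function $\Xi_\lambda(a)$. This function decreases in $\lambda$ on $[0,\frac14]$, where
\begin{equation}\label{e:sph}
e^{-2\lambda a}\leq\Xi_\lambda(a)\lesssim(1+a)e^{-\lambda a},
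\end{equation}
and $|\Xi_\lambda|\leq\Xi_{1/4}$ for $\lambda\geq\frac14$.

\begin{lem}\label{l:energy}
\begin{enumerate}
\item $\lambda^*(\chi\pm\chi')\lesssim\lambda^*(\chi)+\lambda^*(\chi')$.
\item If $\lambda^*(\chi)$ is below a small absolute constant, then it equals $\inf_\psi\lambda(\chi+\psi;\Gamma')$, where $\psi$ runs over the congruence characters of $\Gamma'$.
\item Fix $\rho>0$ and $\F=q^{-1}\Z/\Z$. Consider a sequence of $\F$-valued characters $\chi$ of torsion-free congruence groups $\Gamma'$. Then $\lambda(\chi;\Gamma')\to0$ if and only if there are measurable $\chi$-equivariant maps $v_0,v_1:\HH\to\F$ such that $v_0(w)=v_1(w')$ for a proportion $1-o(1)$ of the pairs at distance $\rho$. In that case we may take $v_0=v_1$.
\end{enumerate}
\end{lem}
\begin{proof}
If $\phi$ has norm $1$ and energy $E$, then $|\phi|$ has energy at most $E$, so $\norm{|\phi|-1}\lesssim\sqrt E$ by Selberg's theorem. Replacing $\phi$ by $\phi/\max(1,|\phi|)$ keeps this bound and does not increase the energy. The product of two such functions proves (1).

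For (2), we may take $\Gamma''$ normal and decompose according to the irreducible representations $V$ of $\Gamma'/\Gamma''$. Let $\phi$ be a $V$-valued equivariant function of norm $1$ and small energy. Then $\phi\phi^*/|\phi|$ is $\Gamma''$-invariant and has small energy. It is therefore close to its mean, which is a scalar by Schur's lemma. Its values have rank at most one, so $\dim V=1$.

For (3), let $\phi$ be as in the first paragraph, with $E\to0$. Then $\phi^q$ is invariant, so it is close to a constant, which we may take to be $1$. Rounding $\phi$ to a $q$-th root of unity gives $e(v_0)$, and $\langle\phi-S_\rho\phi,\phi\rangle\to0$ gives the claim. Conversely, $\langle S_\rho e(v_1),e(v_0)\rangle\to1$ forces $\lambda\to0$.
\end{proof}

\section{Closed geodesics and Hecke translates}
In this section we reduce averages over a sparse set of traces to bounds for certain integral operators on a congruence cover. We also reduce equidistribution to counting.

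\subsection{Translates}
A point $x\in\cP_t$ is a lattice $\Lambda$ on which $\varepsilon_t$ acts through $a_{\ell_t}$. Let $d$ be prime to $6D$, and let $\xi$ satisfy $\xi^2-t\xi+1\equiv0\pmod d$. The ideal $\fa_d=(d,\varepsilon_t-\xi)$ of $\Z[\varepsilon_t]$ is invertible. Hence $x\mapsto x_d=\fa_d\Lambda$ is a bijection of $\cP_t$ that commutes with the flow, and so it preserves $\mu_t$.

Along the orbit of $x$, the lift of $\eta(dw)/\eta(w)^d$ to $\SL_2(\R)$ winds $(\Psi(x_d)-d\Psi(x))/24$ times. Its transformation law gives
\begin{equation}\label{e:mod24}
e\Big(\frac{\Psi(x_d)-d\Psi(x)}{24}\Big)=\Big(\frac\xi d\Big).
\end{equation}
In particular, $\Psi(x_d)\equiv\Psi(x)\pmod{24}$ when $d$ is a square.

A \emph{family} is a set $\cT$ of at least $T^{3\delta}$ regular traces, together with a set $S$ of $\lfloor\delta\log T/(2\log2Z)\rfloor$ primes in $[Z,2Z]$, such that $(\frac{t^2-4}p)=1$ for all $t\in\cT$ and $p\in S$. A random $S$ suits a given regular trace with probability at least $4^{-|S|}=T^{-o(1)}$. Hence \emph{any set of at least $T^{4\delta}$ regular traces contains a family}.

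Fix a family, put $N=\prod_{p\in S}p^2\leq T^\delta$, and choose a root $\xi_t$ modulo $N$ for each $t\in\cT$. The pair $(\Lambda,\fa_N\Lambda)$ is a point $\tilde x=\Gamma_0(N)g\in X_N$, with $\pi_d\tilde x=x_d$ for $d\mid N$. The matrix $A=ga_{\ell_t}g^{-1}$ lies in $\Gamma_0(N)$, and its upper left entry is $\xi_t$ modulo $N$. We choose $t\in\cT$ uniformly at random, and then $x$ according to $\mu_t$.

\subsection{Pairs of geodesics}\label{s:pairs}
Put $s=\delta\LL$, $r=\sqrt\LL$ and $R=5\log\LL$. We will cut each orbit at the times
\[s_0=0,\quad s_1=\tfrac{\LL-s}2-r,\quad s_2=s_1+r,\quad s_3=s_2+s,\quad s_4=s_3+r,\quad s_5=\ell_t.\]
Note that $s_5-s_4=s_1+O(1)$ and $e^{s_4}=T^{1+\delta+o(1)}$.

\begin{prop}\label{p:pairs}
Let $(t,x)$ and $(t',x')$ be independent, and let $v=\pm s_4$. The probability that $\tilde x,\tilde x'$ have representatives $g,g'$ with $\dist(gi,g'i)\leq R$ and $\dist(ga_vi,g'a_vi)\leq R$ is at most $\LL^{O(1)}N^{-1}e^{-s_4}$.
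\end{prop}
\begin{proof}
Write $g^{-1}g'=(\begin{smallmatrix}*&b\\c&*\end{smallmatrix})$. Its entries are at most $\LL^3$, and $|bc|\leq\LL^6e^{-s_4}$. Let $A,A'$ be the attached matrices, and put $y=\tr(A^{-1}A')$ and $\kappa=\tr[A,A']-2$. Direct computation gives
\[y=\frac{\varepsilon_t}{\varepsilon_{t'}}+\frac{\varepsilon_{t'}}{\varepsilon_t}-bc\sqrt{DD'},\qquad4\kappa=(2y-tt')^2-DD'=4DD'bc(1+bc).\]
Thus $|y|\leq Y:=\LL^7T^2e^{-s_4}=T^{1-\delta+o(1)}$ and $|\kappa|\lesssim T^3$. Also $y\equiv\xi_t/\xi_{t'}+\xi_{t'}/\xi_t\pmod N$, which implies $N\mid\kappa$.

If $\kappa=0$ then $bc=0$. The two oriented axes share an endpoint, hence both endpoints by Galois conjugation, so $t=t'$ and $A=A'$. This diagonal case has probability $\lesssim R\LL/(|\cT|T)\lesssim N^{-1}e^{-s_4}$.

If $\kappa\neq0$ then $|bc|\gtrsim T^{-4}$. Given $(A,A')$, the positions of $g,g'$ along the two axes are then confined to a region of area $O(\LL^2)$. Let $m(y)$ be the number of $\Gamma_0(N)$-conjugacy classes of pairs $(A,A')$ that occur for given $t,t',y$. By \eqref{e:euler}, it suffices to prove
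\begin{equation}\label{e:my}
\sum_{|y|\leq Y,\ \kappa\neq0}m(y)\leq\LL^{O(1)}Y/N.
\end{equation}

Since $\kappa\neq0$, each pair generates $M_2(\Q)$, and all pairs with the same $t,t',y$ are $\GL_2(\Q)$-conjugate. Fix one of them. Then $m(y)$ is at most twice the number of lattices $\Lambda\subset\Q^2$, up to scaling, such that both $\Lambda$ and $\fa_N\Lambda$ are stable under $A$ and $A'$. We count these in the tree of $\mathrm{PGL}_2(\Q_p)$ for each $p$. The vertices fixed by $A$ and $A'$ form a subtree. Its diameter is at most $v_p(\kappa)$, because two fixed vertices at distance $i$ make $A,A'$ simultaneously triangular modulo $p^i$.

If $p\mid N$, the fixed set of $A$ is a line, and $\fa_N$ translates it by two steps. So there are at most $v_p(\kappa/N)+1$ choices.

If $p\nmid N$, let $p^i$ be the largest power of $p$ modulo which $A$ and $A'$ are both scalar on some stable lattice. Write $A=z+p^iA_1$ and $A'=z'+p^iA_1'$ accordingly. The common fixed set of $A_1,A_1'$ is a path, since at a vertex with three fixed neighbors both would be scalar modulo $p$. An $A$-stable lattice $\Lambda$ is within distance $i$ of the $A_1$-stable lattice $\Lambda+\Lambda A_1$, and likewise for $A'$. So our subtree lies within distance $i$ of that path, and it has at most $(v_p(\kappa)+1)^2p^i$ vertices.

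Let $f$ be the product of these powers $p^i$. Then $f^2$ divides $D$, $D'$ and $2y-tt'$, so $f^4\mid4\kappa$ and $f\lesssim T^{3/4}$. With $\tau$ the divisor function, the left side of \eqref{e:my} is at most
\[2\sum_{f^2\mid D,\ f\lesssim T^{3/4}}f\sum_y\tau(\kappa/N)^2,\]
where $|y|\leq Y$, $\kappa\neq0$, and $y$ lies in at most two classes modulo $Nf^2$. The terms with $f>T^{1/10}$ contribute $T^{o(1)}(YN^{-1}T^{-1/10}+T^{3/4})\lesssim Y/N$.

For $f\leq T^{1/10}$, write $y=y_0+Nf^2u$ with $|u|\lesssim V=Y/(Nf^2)$, and note that $V\geq T^{1/2}$. Then $\kappa/N$ is an integral quadratic polynomial in $u$. Its leading coefficient is $Nf^4$ and its linear coefficient is prime to $N$, so its content divides $f^4$. By Lagrange interpolation, a primitive quadratic polynomial has at most $2p^{\lfloor i/2\rfloor}$ roots modulo $p^i$. Combining this with Landreau's inequality \cite{La},
\[\tau(n)^2\lesssim\sum_{d\mid n,\ d\leq n^{1/10}}\tau(d)^{O(1)},\]
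we bound the inner sum by $\tau(f^4)^2V\LL^{O(1)}$. Since $\sum_{f\leq T}\tau(f^4)^2/f\leq\LL^{O(1)}$, we obtain \eqref{e:my}.
\end{proof}

\subsection{Broken geodesics}
Let $o=2i$, and let $\DD$ be a small disc about $o$ inside the standard fundamental domain $\mathcal F$. Given $\tilde x=\Gamma_0(N)g$, define $\gamma_0,\dots,\gamma_5\in\Gamma$ by $ga_{s_k}i\in\gamma_k\mathcal F$. Put $w_0=\gamma_0o$ and $w_5=\gamma_5o=Aw_0$. For $1\leq k\leq4$, choose $w_k$ uniformly and independently in $\gamma_k\DD$. Modulo $\Gamma_0(N)$ this is a random closed broken geodesic, freely homotopic to the orbit of $\tilde x$. Its two \emph{halves} are
\[U=[w_0,w_1],\qquad U'=[w_4,w_5],\]
viewed as points of $\Gamma_0(N)\bs\HH^2$.

Let $\mathsf k_a(w,w')$ be the indicator of $|\dist(w,w')-a|\leq R$, normalized to have integral $1$ in $w'$. Put
\[\mathsf k(w_1,\dots,w_4)=\mathsf k_r(w_1,w_2)\,\mathsf k_s(w_2,w_3)\,\mathsf k_r(w_3,w_4).\]

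\begin{lem}\label{l:dom}
There are $K=\LL^{O(1)}$ and an event $\Omega_0$ of probability $1-O(\LL^{-2})$, on which $\dist(w_0,w_1)\leq\LL$, with the following property. Conditionally on $U$, with a representative fixed, the law of $(w_2,w_3,w_4)$ restricted to $\Omega_0$ has density at most $K\mathsf k$. The same holds for $(w_1,w_2,w_3)$ conditionally on $U'$.
\end{lem}
\begin{proof}
By \eqref{e:cusp} we may discard the event that the height exceeds $\LL^2$ at one of the times $s_k$. On the remaining event $\Omega_1$, each $w_k$ is within $2\log\LL+O(1)$ of $ga_{s_k}i$, so $\mathsf k\gtrsim e^{-(s_4-s_1)-3R}$.

On $\Omega_1$ the class of $(\gamma_0,\gamma_1)$ modulo $\Gamma_0(N)$ takes $O(Ne^{s_1+R})$ values. We discard the values of probability less than $\LL^{-2}N^{-1}e^{-s_1-R}$. By Proposition \ref{p:pairs}, the masses that $\Omega_1$ gives to the classes of $(\gamma_0,\gamma_4)$ have sum of squares at most $\LL^{O(1)}N^{-1}e^{-s_4}$. We discard the classes whose mass exceeds $\LL^2$ times this bound. Each of these two steps loses probability $O(\LL^{-2})$.

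On what remains, every value of $(\gamma_2,\gamma_3,\gamma_4)$ has conditional probability at most $\LL^{O(1)}e^{-(s_4-s_1)}$ given $U$. This proves the first claim. For the second, argue backwards from time $s_5$, using $v=-s_4$.
\end{proof}

\subsection{Amplification}
Let $1/\log\LL\leq\vartheta\leq1/2$. There is a set $\cA=\cA_\vartheta$ of $\lfloor e^{\vartheta^2|S|/100}\rfloor$ square divisors of $N$ with the following property: each $d\in\cA$ has at least $\vartheta|S|/8$ prime factors, and at most a proportion $\vartheta$ of them divide any other given element of $\cA$. Indeed, choose the elements independently, including each prime with probability $\vartheta/4$, and apply Chernoff's bound. Put
\[j=\lceil20\LL/\log|\cA|\rceil\asymp\vartheta^{-2}\log\LL.\]
We call $B=(d_1,\dots,d_{2j})\in\cA^{2j}$ \emph{good} if some entry occurs exactly once. The proportion of tuples that are not good is at most $j^{2j}|\cA|^{-j}\leq e^{-10\LL}$.

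Let $F$ be a $\Gamma$-invariant function on $\HH^4$ with $|F|\leq1$. Put $F_d(w_1,\dots,w_4)=F(dw_1,\dots,dw_4)$ and $F_B=\prod_i\mathsf C^iF_{d_i}$. Define an operator on $L^2(\Gamma_0(N)\bs\HH)$, of norm at most $1$, by
\[\cK_B\phi(w_1)=\int_{\HH^3}\mathsf k(w_1,\dots,w_4)F_B(w_1,\dots,w_4)\phi(w_4),\]
where we integrate over $w_2,w_3,w_4$.

\begin{prop}\label{p:amp}
Suppose that $\norm{\cK_B}\leq\LL^{-20j}$ for every good $B$. Then, for any measurable functions $G_d,G'_d$ bounded by $1$,
\[\E\,\Big|\E_{d\in\cA}\,G_d(U)F_d(w_1,\dots,w_4)G'_d(U')\Big|\lesssim\LL^{-2}.\]
\end{prop}
\begin{proof}
Let $I$ be the contribution of $\Omega_0$. Then $I=\E_d\E[cG_dF_dG'_d]$ for a random variable $c$ that does not depend on $d$ and satisfies $|c|\leq1_{\Omega_0}$. Define $M_d:L^2(U')\to L^2(U)$ by $M_d\phi=\E[cF_d\phi(U')\mid U]$, and put $m=\lceil\LL/(4j\log\LL)\rceil$. By Cauchy--Schwarz and Jensen,
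\[I^{2m}\leq\E_d\norm{M_d^*\bar G_d}^{2m}\leq\E_d\langle(M_dM_d^*)^m\bar G_d,\bar G_d\rangle.\]

The right side is an expectation over a Markov chain of samples $\omega_1,\dots,\omega_{2m}$. Here $\omega_{i+1}$ is drawn conditionally on having the same $U'$ as $\omega_i$ if $i$ is odd, and the same $U$ if $i$ is even. Since $c$ does not depend on $d$, H\"older's inequality gives
\[I^{4jm}\leq\E\Big[\prod_i1_{\Omega_0}(\omega_i)\,\Big|\E_d\,G_d(U(\omega_1))\,\overline{G_d(U(\omega_{2m}))}\prod_i\mathsf C^{i-1}F_d(\omega_i)\Big|^{2j}\Big].\]

Lift the samples to $\HH$ so that the shared halves coincide. Their middle parts $(w_1,\dots,w_4)$, traversed alternately forwards and backwards, form a single path. The expression inside the absolute value depends only on $U(\omega_1)$, on this path, and on the point $w_0$ of the last sample. That point lies in $\Gamma o$, within distance $\LL$ of the end of the path, and the end lies in $\Gamma\DD$. By positivity we may sum over all $O(T^2)$ possibilities for this point. By Lemma \ref{l:dom} we may then replace the law of each of the $2m$ steps by $K\mathsf k$.

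Expanding the $2j$-th power, we obtain
\[I^{4jm}\leq K^{2m}\,\E_{B\in\cA^{2j}}\,\E\big|\big((\cK_B\cK_B^*)^mH_B\big)(w_1)\big|,\]
where $H_B$ is the sum over the last point, a function on $\Gamma_0(N)\bs\HH$ with $|H_B|\lesssim T^2$. The law of $w_1$ on this surface has density $O(N)$. Hence
\[I^{4jm}\lesssim K^{2m}T^3\,\E_B\norm{\cK_B}^{2m}\leq K^{2m}T^3\big(\LL^{-40jm}+e^{-10\LL}\big)\lesssim K^{2m}e^{-8\LL}.\]
Since $4jm\leq2\LL/\log\LL$ and $K^{1/j}=O(1)$, we conclude that $I\lesssim\LL^{-4}$.
\end{proof}

\subsection{Equidistribution}
The following consequence of the work of Einsiedler, Lindenstrauss, Michel and Venkatesh reduces our equidistribution statements to lower bounds for counts.

\begin{prop}\label{p:equi}
As $t\to\infty$, any subsets $\cC'\subseteq\cC^t$ with $|\cC'|\geq t^{-o(1)}|\cC^t|$ equidistribute.
\end{prop}
\begin{proof}
Split $\cC'$ according to the discriminant $d=D/u^2$. There are $t^{o(1)}$ parts, so it is enough to treat those of length $t^{1-o(1)}$. The normalized measure on such a part is flow invariant and is at most $d^{o(1)}$ times the measure on all geodesics of discriminant $d$. The criterion \cite[Theorem 4.2]{ELMV} for convergence to $\mu$ requires only upper bounds for the mass in the cusp and for the mass of nearby pairs, and it allows a loss of $d^{o(1)}$ in each. These bounds are proved for the full measure in \cite[\S3]{ELMV}, so they hold for ours.
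\end{proof}

\section{Proof of the main theorems}
\subsection{The characteristic function}
We study
\[\varphi_t(\theta)=\int e(\theta\Psi)\,d\mu_t,\qquad\theta\in\R/\Z.\]
Put $\beta_1=(\log\LL)^5/\LL$. The \emph{major arcs} consist of the $\theta$ within $\beta_1$ of $\frac1{24}\Z$, and the \emph{minor arcs} are their complement. The next two propositions are uniform in $\theta$.

\begin{prop}\label{p:major}
Let $\theta=a/24+\beta$ with $a\in\Z$ and $|\beta|\leq\beta_1$. For all but $O(T^{4\delta})$ traces $t\in[T,2T]$,
\[|\varphi_t(\theta)-\varphi_t(a/24)e^{-6|\beta|\ell_t}|\lesssim\LL^{-1/20}.\]
\end{prop}

\begin{prop}\label{p:minor}
Let $\theta$ lie in the minor arcs. For all but $O(T^{4\delta})$ traces $t\in[T,2T]$ we have $|\varphi_t(\theta)|\lesssim\LL^{-2}$.
\end{prop}

Any $T^{4\delta}$ regular traces contain a family, so it is enough to prove each bound on average over an arbitrary family. We do this in \S\S\ref{s:indep}--\ref{s:minor}, after deducing the theorems.

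\subsection{Fourier inversion}
\begin{proof}[Proof of Theorem \ref{t:local}]
By Fubini's theorem, all but $O(T^{5\delta})$ traces $t\in[T,2T]$ are regular and satisfy the two propositions outside a set of $\theta$ of measure $\LL^{-2}$. Note that $\int_\R e^{-6|\beta|\ell}e(-n\beta)d\beta=P(n,\ell)$. For such $t$ we get
\[\mu_t(\Psi=n)=\sum_{a\bmod24}\varphi_t\Big(\frac a{24}\Big)e\Big(-\frac{an}{24}\Big)P(n,\ell_t)+O(\beta_1\LL^{-1/20}).\]
The sum over $a$ is $24\mu_t(\Psi\equiv n\bmod24)$, and the orbits outside $\cC^t$ are negligible. For large $T$ this gives the inequality in the theorem. Let $\cE$ be the set of $t$ for which that inequality fails for some $n$. It does not depend on $\delta$, and $\delta$ can be taken arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:duke}]
The ideals $\fa_d$ represent every narrow class of $\Z[\varepsilon_t]$, so they act transitively on the geodesics of discriminant $D$. By \eqref{e:mod24}, each of them induces a permutation of the residues of $\Psi$ modulo $24$. Hence all residues that occur among these geodesics occur equally often. These geodesics form a proportion at least $\prod_{p\mid D}(1-1/p)^2$ of $\cC^t$. So $\fS_t(n)\gtrsim(\log\ell_t)^{-2}$ for admissible $n$. Since $P(n,\ell_t)\gtrsim\ell_t^{-1.02}$, the main term in Theorem \ref{t:local} dominates, and Proposition \ref{p:equi} applies.
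\end{proof}

\begin{proof}[Proof of Theorem \ref{t:short}]
Put $c_a(t)=L(1,D)\varphi_t(a/24)$ for $a\in\Z/24\Z$. We claim that the mean of $c_a$ over any interval $I\subseteq[T,2T]$ of length at least $T^\epsilon$ is $1_{a=0}+o(1)$. Linking numbers are equidistributed in residue classes when geodesics are ordered by length \cite{BE}. With the prime geodesic theorem this gives $\sum_{t\leq T}2t\,c_a(t)=(1_{a=0}+o(1))T^2$. So it suffices to show that $c_a$ can be approximated in mean, uniformly on such intervals, by periodic functions. Taking $\delta<\epsilon/2$, we may ignore irregular traces.

For the factor $L(1,D)$ we argue as in \cite{By,SY}. By \eqref{e:euler},
\[L(1,D)\sim\prod_{p\leq Z}v_p(t),\qquad v_p(t)=\sum_ip^{-i}\big(1-\chi_{D/p^{2i}}(p)/p\big)^{-1},\]
where the sum is over those $i\geq0$ for which $D/p^{2i}$ is a discriminant. Each $v_p$ is bounded, and is locally constant on $\Z_p\setminus\{\pm2\}$. We have $v_p=1+b_p+O(p^{-2})$, where $b_p=((\frac Dp)+1_{p^2\mid D})/p$ has period $p^2$ and mean $O(p^{-2})$.

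Fix a large $y$, and expand the first two moments of $\prod_{y<p\leq Z}(1+b_p)$ over $I$ as sums over squarefree $m$. The terms with $m>|I|^{1/10}$ contribute $o(1)$ by Rankin's trick, and the others have period $m^2$. Hence this product differs from $1$ by $O(1/y)+o(1)$ in mean square. Since $\prod_{p\leq y}v_p\leq(\log y)^{O(1)}$, the function $L(1,D)$ has the required approximation.

For the factor $\varphi_t(a/24)$, restrict to the $t$ with the following property: for every unit $v$ modulo $24$ and each sign, some prime $p\leq y$ with $p\equiv v$ and $p\nmid D$ has a root $\xi$ with $(\frac\xi p)$ of that sign. This condition is periodic, and its density tends to $1$ as $y\to\infty$. For such $t$, \eqref{e:mod24} gives $\varphi_t(a/24)=(\pm1)^a\varphi_t(va/24)$. So $\varphi_t(a/24)=0$ for odd $a$.

For even $a$, the function $e(a\Psi/24)$ is a character of $\SL_2(\Z/12\Z)$ evaluated at $A$. We may replace it by the average of its $v$-th powers, which depends only on the $\GL_2(\Z/12\Z)$-conjugacy class of $A$. If $u$ is the content, then $A=z+uA_1$, where $A_1$ is conjugate to its companion matrix over $\Z_2$ and $\Z_3$. So this class is determined by $t$ and the powers of $2$ and $3$ in $u$. The length contributed by content $u$ is multiplicative in $u$. It follows that $\varphi_t(a/24)$ agrees with a locally constant function of $t\in(\Z_2\setminus\{\pm2\})\times(\Z_3\setminus\{\pm2\})$. This proves the claim.

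Now take $T=\sqrt x$. The claim shows that $\sum|\cP_t|\sim h$ and $\sum|\cP_t|\fS_t(n)\sim h$, where both sums run over $x<e^{\ell_t}\leq x+h$. The traces in $\cE$ contribute $x^{1/2+o(1)}$ geodesics, so summing Theorem \ref{t:local} gives the count. The traces with $|\cC^t_n|<\LL^{-2}|\cC^t|$ contribute a negligible part of it, and Proposition \ref{p:equi} applies to all the others.
\end{proof}

\subsection{Independence of the translates}\label{s:indep}
For the major arcs we take $\vartheta=1/2$, so that $j\asymp\log\LL$.

\begin{lem}\label{l:indep}
Suppose that $d_1$ occurs only once in $B\in\cA^{2j}$. If $|f_i|\leq1$ on $X$ and $\int_Xf_1=0$, then $|\int_{X_N}\prod_if_i\circ\pi_{d_i}|\lesssim\exp(-\LL^{1/3})$.
\end{lem}
\begin{proof}
Let $k\geq|S|/16$ be the number of primes dividing $d_1$. For $i\geq2$, let $E_i$ be the set of those that do not divide $d_i$, so that $|E_i|\geq k/2$. By convexity, among any $a$ of these sets there are $b$ whose intersection has size at least $4^{-b}k$, provided $b\leq\max(1,a/4)$. Remove such groups repeatedly, taking $b$ as large as possible subject to $b\leq\frac14\log k$. This partitions $\{2,\dots,2j\}$ into $m\lesssim\log\log\LL$ groups, each with an intersection of size at least $k^{3/5}$. We can therefore find disjoint sets $S_1,\dots,S_m$ of primes dividing $d_1$, each of size at least $\sqrt\LL$, such that every $d_i$ with $i\geq2$ is prime to one of these sets.

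A point of $X_N$ is a lattice together with independent uniform choices of a sublattice with cyclic quotient of order $p^2$, for $p\in S$. Regard the choices for $p\in S_b$ as a single variable $y_b$. Every factor except the first is independent of some $y_b$. Apply Cauchy--Schwarz once in each variable. This removes those factors and bounds the $2^m$-th power of our integral by
\[\E\prod_{\iota\in\{0,1\}^m}\mathsf C^{|\iota|}(f_1\circ\pi_{d_1})(y_1^{\iota_1},\dots,y_m^{\iota_m}),\]
where $y_b^0,y_b^1$ are independent copies of $y_b$.

Condition on the distance $i_p$ in the tree between the two choices at each $p$, and put $M_b=\prod_{p\in S_b}p^{i_p}$. The conditional expectation is the left side of \eqref{e:box} for $f_1$. Outside an event of probability $m2^{-\sqrt\LL}$, the two choices differ for at least half of the primes in each $S_b$, and then $M_b\geq2^{\sqrt\LL}$. So the expectation is $O(2^{m-\sqrt\LL/5})$. The lemma follows because $2^m\leq(\log\LL)^{O(1)}$.
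\end{proof}

\subsection{Proof of Proposition \ref{p:major}}
Take
\[F(w_1,\dots,w_4)=\tfrac12\Big(e\big(\beta J(w_2,w_3)\big)-\int_Xe\big(\beta J_{\dist(w_2,w_3)}\big)\Big).\]
Then $\cK_B=\cK_0\cK'\cK_0$, where $\cK_0$ has kernel $\mathsf k_r$ and $\norm{\cK'}\leq1$. By Selberg's theorem, $\cK_0$ is within $O(e^{-r/8})$ of the projection onto the constants. For good $B$, Lemma \ref{l:indep} applied at each radius gives $|\langle\cK'1,1\rangle|\lesssim\exp(-\LL^{1/3})$. So Proposition \ref{p:amp} applies.

Let $0\leq b\leq\LL-s$. Define $G'_d(U')=e(\beta\int\sigma)$, where the integral is over the initial piece of length $b$ of $[dw_4,dw_5]$. Define $G_d(U)$ in the same way, using the initial piece of length $\max(b-s_1,0)$ of $[dw_0,dw_1]$. If a segment is too short, we use all of it. We claim that for each $d$, outside an event of probability $O(\LL^{-1/20})$,
\begin{equation}\label{e:approx}
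2G_dF_dG'_d=\Big(e\big(\beta J_s(x_da_{s_2})\big)-e^{-6|\beta|s}\Big)\,e\big(\beta J_b(x_da_{s_3})\big)+O(\LL^{-1/5}).
\end{equation}

Indeed, by \eqref{e:cusp} we may assume that the orbit of $x$ has height at most $\LL^{1/20}$ at the times $s_k$. The endpoints of our three pieces are then within $\frac3{20}\log\LL+O(1)$ of points on the orbit of $x_d$, at times depending only on $b$. Since $x_d$ also has law $\mu_t$, we may assume that these points have height at most $\LL^{1/20}$. The arcs joining them to the endpoints contribute $O(\LL^{1/4})$ to $\int\sigma$. By Stokes's theorem, the resulting quadrilaterals contribute $O(1)$.

Modulo $\ell_t$, the time intervals obtained in this way agree with those in \eqref{e:approx}, up to $O(1)$ intervals of length $O(r)$. By \eqref{e:cusp} and Markov's inequality, the integral of the height over these is at most $\LL^{3/4}$ outside an event of probability $O(\LL^{-1/5})$. As $|\beta|\leq\beta_1$, the claim now follows from Lemma \ref{l:haar}.

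Put $\Phi_t(b)=\int e(a\Psi/24+\beta J_b)\,d\mu_t$. Both $\mu_t$ and the factor $e(a\Psi/24)$ are invariant under the flow and under $x\mapsto x_d$. Multiply \eqref{e:approx} by this factor, average over $x$ and $d$, and apply Proposition \ref{p:amp}. This gives
\[\E_{t\in\cT}\big|\Phi_t(b+s)-e^{-6|\beta|s}\Phi_t(b)\big|\lesssim\LL^{-1/20}.\]
Use this for the $1/\delta$ values $b=0,s,\dots,\LL-s$. Since $\Phi_t(0)=\varphi_t(a/24)$, and $\Phi_t(\LL)=\varphi_t(\theta)+O(\LL^{-1/5})$ by \eqref{e:cusp}, the proposition follows.\qed

\subsection{Small twists}
For a nonempty set $P$ of primes greater than $3$, put
\[\tau_P=\sum_{Q\subseteq P}(-1)^{|Q|}\sigma_{\prod_{p\in Q}p^2}.\]
This is a closed form with periods in $24\Z$. The minor arcs require lower bounds for $\lambda^*(\theta\tau_P)$, and we begin with small $\theta$.

\begin{lem}\label{l:small}
There is an absolute $\beta_0>0$ such that, for large $T$, any set $P$ of four primes in $S$, and $0<|\beta|\leq\beta_0$, we have $|\beta|\leq\lambda^*(\beta\tau_P)\lesssim|\beta|^{1/2}$.
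\end{lem}
\begin{proof}
The function $\phi_0(w)=e(\beta\int_o^w\tau_P)$ is equivariant. By \eqref{e:J1}, the ratio $\phi_0(w')/\phi_0(w)$ is within $O(|\beta|^{1/2})$ of $1$ in $L^2$ over pairs at distance $1$. This gives the upper bound.

Suppose that the lower bound fails. On some congruence cover there is then an equivariant unit vector $\phi$ with spectral support in $[0,|\beta|]$. We have $\norm{S_1\phi-\phi}\leq2|\beta|$ and $\norm{|\phi|-1}\lesssim|\beta|^{1/2}$. Hence the invariant function $\psi=\phi/\phi_0$ satisfies $\norm{S_1\psi-\psi}\lesssim|\beta|^{1/2}$. By Selberg's theorem, $\psi$ is within $O(|\beta|^{1/2})$ of a constant of modulus $1$. With $a=1/|\beta|$, \eqref{e:sph} gives
\[\langle S_a\phi_0,\phi_0\rangle=\langle S_a\phi,\phi\rangle+O(|\beta|^{1/2})\geq e^{-2}-O(|\beta|^{1/2}).\]
On the other hand, \eqref{e:box} and Lemma \ref{l:haar} show that the left side is $e^{-96}+O(|\beta|^{1/2}+Z^{-2/5})$. This is a contradiction.
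\end{proof}

\subsection{A stable form of Ihara's lemma}\label{s:ihara}
Fix a prime $q$, and let $\F=q^{-1}\Z/\Z$. For a character $\chi$ and a matrix $\alpha$, write $(\chi|\alpha)(\gamma)=\chi(\alpha\gamma\alpha^{-1})$, and abbreviate $\chi|\diag(m,1)$ to $\chi|m$. We need the following consequence of the congruence subgroup property \cite[Lemma 4.6.3]{CDT}.

\begin{thm*}[Ihara; Calegari--Dimitrov--Tang]
Let $M\geq3$, let $p\nmid qM$ be prime, and let $\chi,\chi':\Gamma(M)\to\F$ be characters. If $\chi=\chi'|p$ on $\Gamma(M)\cap\Gamma_1(p)$, then $\chi$ vanishes on a congruence subgroup.
\end{thm*}

We show that an approximate version holds when two primes are available.

\begin{prop}\label{p:ihara}
Consider a sequence of characters $\chi:\Gamma_0(M)\to\F$ and of distinct primes $p_2,p_3\to\infty$ not dividing $M$, where $M$ may vary. If $\lambda^*(\chi-\chi|p_i^2)\to0$ for $i=2,3$, then $\lambda^*(\chi)\to0$.
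\end{prop}
\begin{proof}
A congruence character of $\Gamma_0(Mp_i^2)$ has level dividing a power of $6Mp_i$, since $\SL_2(\Z_p)$ is perfect for $p\geq5$. By Lemma \ref{l:energy}(2), there are a power $M'$ of $6M$ and an integer $l\geq2$ such that
\begin{equation}\label{e:edge}
\lambda\big(\chi-\chi|p_i^2;\Gamma(M'p_i^l)\big)\to0\qquad(i=2,3).
\end{equation}

\emph{Step 1: a cube.}
Let $\cX=\SL_2(\Q)\bs\SL_2(\mathbb A)$, and number the places $\infty,p_2,p_3$ as $1,2,3$. Let $\rho$ be a large absolute constant. At place $1$, put $K_1^0=\mathrm{SO}(2)$, $b_1=a_\rho$ and $K_1^*=\{\pm1\}$. At places $i=2,3$, put $K_i^0=\SL_2(\Z_{p_i})$ and $b_i=\diag(1/p_i,p_i)$, and let $K_i^*$ be the principal congruence subgroup of level $p_i^l$. In all three cases put $K_i^1=b_iK_i^0b_i^{-1}$, so that $K_i^*\subset K_i^0\cap K_i^1$. Let $K'$ be the principal congruence subgroup of level $M'$ at the remaining places.

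The faces of the three-dimensional cube are indexed by $\nu\in\{0,1,*\}^3$. The compact group $K_\nu=K'\prod_iK_i^{\nu_i}$ acts freely on $\cX$. Let $E_\nu$ denote averaging over $K_\nu$. If the faces $\nu,\nu'$ meet, then $E_\nu E_{\nu'}=E_{\nu\cap\nu'}$. If they are disjoint, then $\{\nu_i,\nu'_i\}=\{0,1\}$ for some $i$. In that case the two spectral gaps show that $E_\nu E_{\nu'}$ has norm at most $\kappa$ on functions of mean zero, where $\kappa$ is as small as we wish once $\rho,p_2,p_3$ are large.

A \emph{cochain} $c$ assigns to each edge $\nu$ of the cube a measurable $K_\nu$-invariant function $c_\nu:\cX\to\F$. Its coboundary, taken pointwise, assigns to each square $\nu$ a $K_\nu$-invariant function $R_\nu$. The signed sum of the six functions $R_\nu$ is zero. Let $r_\nu$ be the indicator of $R_\nu\neq0$, and call $\epsilon=\sum_\nu\int r_\nu$ the \emph{defect} of $c$.

\emph{Step 2: a cochain with small defect.}
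Choose a measurable $u:\HH\to\F$ that is $\chi$-equivariant under $\Gamma(M')$. The space $\cX/K_{(*,0,0)}$ consists of the pairs $(w,w')$ at distance $\rho$, modulo $\Gamma(M')$. Put $c_{(*,0,0)}=u(w')-u(w)$.

By strong approximation, right translation by $b_2$ acts on such functions as pullback by a matrix $\alpha\in\Gamma_0(M)\diag(p_2,1/p_2)$, and $\chi|\alpha=\chi|p_2^2$. Let $v$ be the map supplied by \eqref{e:edge} and Lemma \ref{l:energy}(3). Put
\[c_{(0,*,0)}=u\circ\alpha-u+v,\]
which is a function on $\Gamma(M'p_2^l)\bs\HH$. Define $c_{(0,0,*)}$ in the same way, and define $c$ on the parallel edges by translating by the $b_i$.

Then $R_{(*,*,0)}=\pm(v(w')-v(w))$. So on the four squares containing direction $1$, the coboundary vanishes outside a set of measure $o(1)$. Hence $R_{(0,*,*)}$ and $R_{(1,*,*)}$ agree outside a set of measure $o(1)$. By the spectral gap in direction $1$, both equal one constant outside such a set. We remove this constant by adding a constant to $c_{(0,*,1)}$ and $c_{(1,*,1)}$. The defect is now $o(1)$.

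\emph{Step 3: local correction.}
We claim that a cochain with sufficiently small defect $\epsilon$ can be made closed by changing it on sets of total measure at most $16\epsilon$. For a square, edge or vertex $\phi$, put
\[W_\phi=\sum_{\nu\supseteq\phi}E_\phi r_\nu,\qquad V_\phi=\sum_{\nu\not\supseteq\phi}E_\phi r_\nu,\qquad\Sigma_\phi=\{W_\phi>14V_\phi\},\]
where $\nu$ runs over squares. For a square $\phi$, the set $\Sigma_\phi$ is null.

We first show that $\int_{\Sigma_\phi}W_\phi\geq c_0\epsilon$ for some $\phi$, with an absolute $c_0>0$. If not, then since $W_\phi\leq3$, every $\phi$ satisfies
\[\norm{W_\phi}^2\leq3c_0\epsilon+14\sum_{\nu\not\supseteq\phi}\langle W_\phi,r_\nu\rangle.\]
If $\nu$ is disjoint from $\phi$, the inner product is at most $\epsilon^2+2\kappa\epsilon$. Otherwise it is at most $\norm{W_{\phi\cap\nu}}^2$, and $\phi\cap\nu$ is a proper face of $\phi$. Passing from vertices to edges to squares, we get
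\[\epsilon=\sum_{\text{squares }\nu}\norm{W_\nu}^2\lesssim(c_0+\kappa+\epsilon)\epsilon.\]
This is impossible if $\epsilon>0$ and $c_0,\kappa,\epsilon$ are small.

We now correct $c$ on $\Sigma_\phi$. Choose a Borel section of $\cX\to\cX/K_\phi$, so that each fiber has coordinates $k=(k_1,k_2,k_3)\in\prod_iK_i^{\phi_i}$, and choose one more point $k^0$ in this group at random.

Suppose that $\phi$ is a vertex. On a fiber, the three squares through $\phi$ give functions $R_{12}(k_1,k_2)$, $R_{23}(k_2,k_3)$ and $R_{31}(k_3,k_1)$. Their sum $Y(k)$ is nonzero with probability at most $V_\phi$. Put
\[h_1(k_1)=-R_{31}(k_3^0,k_1),\quad h_2(k_2)=R_{23}(k_2,k_3^0),\quad h_3(k_3)=h_1(k_1^0)+R_{31}(k_3,k_1^0).\]
Changing the three edges through $\phi$ by these functions replaces $R_{ab}$ by $R'_{ab}=R_{ab}-h_a+h_b$, and it leaves the other squares alone. We have
\begin{gather*}
R'_{12}=Y(k_1,k_2,k_3^0),\qquad R'_{23}=Y(k_1^0,k_2,k_3)-Y(k_1^0,k_2,k_3^0),\\
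R'_{31}=Y(k)-R'_{12}-R'_{23}.
\end{gather*}
So, on average over $k^0$, the new value of $W_\phi$ is at most $7V_\phi\leq W_\phi/2$. The supports of the $h_a$ have expected total measure at most $4W_\phi$ in the fiber.

If $\phi$ is an edge, its two squares give functions $R_a(k_a)$ and $R_b(k_b)$ that differ with probability at most $V_\phi$. Changing the edge subtracts $R_a(k_a^0)$ from both, and the same two bounds hold.

In both cases there is a $k^0$ for which the decrease in the defect, minus $\frac1{16}$ of the measure changed, is at least $\frac14\int_{\Sigma_\phi}W_\phi$. Now iterate. The defect decreases geometrically, and the total measure changed is at most $16\epsilon$. By the Borel--Cantelli lemma, the cochains converge almost everywhere to a closed cochain $\tilde c$.

\emph{Step 4: recovering characters.}
Fix the shape of a closed quadrilateral or hexagon in $\HH$ with all sides of length $\rho$, oriented alternately. The alternating sum of $\tilde c_{(*,0,0)}$ over its sides is a $K_2^0$-invariant function on $\cX$. Since $\tilde c$ is closed, it equals the same sum for $\tilde c_{(*,1,0)}$, which is $K_2^1$-invariant. By the spectral gap it is constant. The corresponding sum for $c$ is zero, and $\tilde c=c$ outside a set of measure $o(1)$. So the constant is zero.

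For nearby points $w,w'$, put $g(w,w')=\tilde c_{(*,0,0)}(w,y)-\tilde c_{(*,0,0)}(w',y)$, where $y$ is at distance $\rho$ from both. The quadrilaterals show that the choice of $y$ does not matter. The hexagons show that $g(w,w')+g(w',w'')=g(w,w'')$ almost everywhere. As $\HH$ is simply connected, $g(w,w')=u_0(w')-u_0(w)$ for a measurable $u_0$. Then $\tilde c_{(*,0,0)}(w,y)+u_0(w)$ is essentially constant as $w$ moves on the circle about $y$, so
\[\tilde c_{(*,0,0)}(w,y)=u_1(y)-u_0(w)\]
almost everywhere. The pair $(u_0,u_1)$ is unique up to a common constant. Both functions are therefore equivariant for one character $\chi_0:\Gamma(M')\to\F$. Applying Lemma \ref{l:energy}(3) to $u-u_0$ and $u-u_1$ gives $\lambda^*(\chi-\chi_0)\to0$.

In the same way, $\tilde c_{(*,1,0)}$ gives a character $\chi_1|\alpha$, with $\chi_1:\Gamma(M')\to\F$. Closedness on the square $(*,*,0)$ shows that $\chi_0=\chi_1|\alpha$ on $\Gamma(M'p_2^l)$.

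\emph{Step 5: $\chi_0$ is a congruence character.}
Write $p=p_2$ and $\Gamma^{(i)}=\diag(p^i,1)^{-1}\Gamma(M')\diag(p^i,1)$. Then $\chi_0$ and $\chi_1|\alpha$ are characters of $\Gamma^{(0)}$ and $\Gamma^{(2)}$. They agree on a normal subgroup $\Gamma'$ of $\Gamma^{(1)}$ with quotient $\SL_2(\Z/p^{l'}\Z)$, for some $l'$. Their common restriction is invariant under conjugation by $\Gamma^{(0)}\cap\Gamma^{(1)}$ and $\Gamma^{(2)}\cap\Gamma^{(1)}$. These two groups are the preimages of opposite Borel subgroups modulo $p$, so they generate $\Gamma^{(1)}$.

Since $H^2(\SL_2(\Z/p^{l'}\Z),\F)=0$ for $p\nmid6q$, the restriction extends to a character $\chi'|p$ of $\Gamma^{(1)}$. The index of $\Gamma'$ in $\Gamma(M')\cap\Gamma_1(p)$ is a power of $p$, so $\chi_0=\chi'|p$ on the latter group. By the theorem quoted above, $\chi_0$ vanishes on a congruence subgroup. Hence $\lambda^*(\chi)=\lambda^*(\chi-\chi_0)\to0$.
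\end{proof}

\subsection{Proof of Proposition \ref{p:minor}}\label{s:minor}
We now take $\vartheta=1/\log\LL$, so that $j\asymp(\log\LL)^3$, and
\[F(w_1,\dots,w_4)=e\big(\theta J(w_1,w_2)+\theta J(w_2,w_3)+\theta J(w_3,w_4)\big).\]
Put $G_d(U)=e(\theta J(dw_0,dw_1))$ and $G'_d(U')=e(\theta J(dw_4,dw_5))$. The closed form $\sigma_d-\sigma$ has the same integral over the broken geodesic as over the orbit of $\tilde x$. Hence $e(\theta\Psi(x_d))$ equals $G_dF_dG'_d$ times a factor of modulus $1$ that does not depend on $d$. It follows that
\[\E_{t\in\cT}|\varphi_t(\theta)|\leq\E\big|\E_d\,e(\theta\Psi(x_d))\big|=\E\big|\E_d\,G_dF_dG'_d\big|.\]

The form $\sigma_B=\sum_i(-1)^i\sigma_{d_i}$ is closed, and $\cK_B$ is unitarily equivalent to a product of three radial averages twisted by the character of $\theta\sigma_B$. By \eqref{e:sph},
\[\norm{\cK_B}\lesssim\LL\exp\big(-(s-R)\min(\lambda^*(\theta\sigma_B),\tfrac14)\big).\]
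We have $\beta_1s=\delta(\log\LL)^5$, while $j\log\LL\asymp(\log\LL)^4$. By Proposition \ref{p:amp}, it therefore suffices to show that
\begin{equation}\label{e:gap}
\lambda^*(\theta\sigma_B)\gtrsim\beta_1
\end{equation}
uniformly for good $B$ and for $\theta$ in the minor arcs. Suppose instead that $\lambda^*(\theta\sigma_B)=o(\beta_1)$ along a sequence with $T\to\infty$.

Let $d_0$ occur once in $B$, and choose four disjoint pairs of primes dividing $d_0$ at random. Another given entry of $B$ has a prime factor in each of the four pairs with probability at most $(2\vartheta)^4=o(1/j)$. So we can fix the pairs in such a way that every other entry is prime to one of them. Let $P$ be any of the $16$ sets containing one prime from each pair.

For $p\in P$, choose $\gamma_p\in\SL_2(\Z)$ congruent to $(\begin{smallmatrix}1&0\\p&1\end{smallmatrix})$ modulo $p^2$ and to the identity modulo $N/p^2$. For $g\in\GL_2^+(\Q)$, the form $g^*\sigma$ depends only on the lattice $\Z^2g$ up to scaling. The element $\gamma_p$ fixes the lattice of $\sigma_d$ if $p\nmid d$, and otherwise moves it by distance $2$ in the tree at $p$. Therefore
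\[\prod_{p\in P}(1-\gamma_p^*)\,\sigma_B=\pm\prod_{p\in P}(1-\gamma_p^*)\,\sigma_{d_0}=\pm g^*\tau_P\]
for some $g\in\GL_2^+(\Q)$. By Lemma \ref{l:energy}(1), $\lambda^*(\theta\tau_P)=o(\beta_1)$.

By Dirichlet's theorem, $v\theta=u+\beta$ with $(u,v)=1$, $v=O(1)$ and $|\beta|\leq\beta_0$. Then $\lambda^*(\beta\tau_P)=\lambda^*(v\theta\tau_P)=o(\beta_1)$, so $\beta=o(\beta_1)$ by Lemma \ref{l:small}. Since $\theta$ lies in the minor arcs, $v\nmid24$. The upper bound in Lemma \ref{l:small} now gives $\lambda^*(\frac uv\tau_P)\to0$. Pass to a subsequence on which $u/v$ is constant modulo $1$. Some multiple of $u/v$ has the form $\theta_0=a/(24q)$, with $q$ prime and $q\nmid a$. By Lemma \ref{l:energy}(1) and invariance under conjugation,
\[\lambda^*(\theta_0\tau_{P\cup\{5\}})\to0\]
for all $16$ sets $P$.

These characters take values in $\F=q^{-1}\Z/\Z$, and adjoining a prime $p$ to the index set replaces a character $\chi$ by $\chi-\chi|p^2$. Hence Proposition \ref{p:ihara} removes the four pairs one at a time, leaving $\lambda^*(\theta_0\tau_{\{5\}})=0$.

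The group $\Gamma_0(25)$ has finitely many congruence characters, and $\lambda(\,\cdot\,;\Gamma_0(25))$ vanishes only at the trivial character. By Lemma \ref{l:energy}(2), the character of $\theta_0\tau_{\{5\}}$ is a congruence character. In other words,
\[\big(\eta(25w)/\eta(w)\big)^{a/q}=e(aw/q)\big(1+e(w)+\cdots\big)^{a/q}\]
is a modular function for a congruence subgroup, holomorphic on $\HH$. Its Fourier coefficients are rational, so they have bounded denominators (multiply by a power of $\Delta$ and apply \cite[Theorem 3.52]{Sh}). But its $m$-th coefficient has the same $q$-adic valuation as $\binom{a/q}m$, and this tends to $-\infty$. The contradiction proves \eqref{e:gap}.\qed

\end{document}
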